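\documentclass[preprint,12pt]{elsarticle}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}
\biboptions{numbers,sort&compress}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\one}{\mathbf{1}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\norminf}[1]{\lVert #1\rVert_\infty}

\begin{document}

\begin{frontmatter}

\title{Asymptotic Equivalence of a Multi-Dimensional L\'evy-Driven Stochastic
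Differential Equation and Gaussian White Noise: The Sharp Smoothness Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider an ergodic stochastic differential equation in dimension
\(d\ge2\), driven by a Brownian motion and an independent L\'evy process, with
an unknown \(\beta\)-H\"older drift. We prove that the drift experiment is
locally asymptotically equivalent to a Gaussian white noise model, in the sense
of Le Cam, if and only if \(\beta>d/2-1\). This threshold lies below the
threshold \(d/2\) of nonparametric regression. It is new even for reversible
diffusions, where the known sufficient condition grows like \(1.2\,d\). Only
the invariant density has to be localized, and a vanishing fraction of the path
suffices to do so, which gives a global version of the result. The equivalence
extends to high-frequency discrete observations. The proof corrects the
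fluctuations of the occupation measure by a predictable triangular feedback.
Finally, we show that a Lipschitz compositional structure does not move the
threshold, although it removes the dimension from the rate of convergence.
\end{abstract}

\end{frontmatter}

\section{Introduction}

Let \(d\ge2\), and let \(X=(X_t)_{t\ge0}\) be the \(d\)-dimensional process
\begin{equation}\label{eq:model}
X_t=\eta+\int_0^t b(X_s)\,ds+W_t+J_t,\qquad t\ge0 .
\end{equation}
Here \(W\) is a standard Wiener process, \(J\) is a L\'evy process with L\'evy
measure \(\nu\) and no Gaussian part, and \(\eta\), \(W\), \(J\) are
independent with known laws. The drift \(b\) has H\"older smoothness \(\beta\)
and is unknown on \(Q:=[0,1]^d\). One path is observed, either on the whole
interval \([0,T]\) or at the times \(0,\Delta,\dots,n\Delta=T\), and
\(T\to\infty\).

Much of the literature on this problem shows that a particular result for
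nonparametric regression survives when the sample size is replaced by \(T\).
Examples are Schmisser~\cite{sch14} and Dexheimer~\cite{dex25} for jump
diffusions, and Nickl and Ray~\cite{nic-ray20} for Bayesian methods. In the
same spirit, the dimension-free rates of Schmidt-Hieber~\cite{sch-hie20} for
deep neural networks were carried over to diffusions by Oga and
Koike~\cite{oga-koi24}, and to L\'evy-driven equations by Noguchi and
Ogihara~\cite{nog-ogi26}. Each such transfer needs its own martingale and mixing
arguments. The question behind all of them is whether the drift experiment
\emph{is} a Gaussian regression experiment. If the two are asymptotically
equivalent in Le Cam's sense, then every estimator, test or confidence set in
one has a counterpart in the other with the same asymptotic risk, for all
bounded losses.

For independent data the answer is known. Regression and density estimation on
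an interval are equivalent to Gaussian white noise when \(\beta>1/2\)
\cite{bro-low96,nus96,bro-etal02}, but not when \(\beta=1/2\) \cite{bro-zha98}.
For \(d\)-dimensional regression, Rei{\ss}~\cite{rei08} proved equivalence
above the critical smoothness \(d/2\). Scalar diffusions were treated by
Delattre and Hoffmann~\cite{del-hof02} and by Dalalyan and
Rei{\ss}~\cite{dal-rei06}. Mariucci~\cite{mar15} considered jump diffusions
whose drift depends only on time.

The closest work is Dalalyan and Rei{\ss}~\cite{dal-rei07}, which concerns
continuously observed reversible diffusions in \(\bbR^d\). It proves
equivalence on neighbourhoods in which both the drift and the invariant density
are localized. These neighbourhoods can be attained by estimators when
\begin{equation}\label{eq:DR}
\beta>\tfrac12\Bigl(d-1+\sqrt{2(d-1)^2-1}\Bigr).
\end{equation}
To our knowledge, \eqref{eq:DR} has not been improved, and no necessary
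condition is known.

We show that the exact condition is
\begin{equation}\label{eq:threshold}
\beta>\frac d2-1 .
\end{equation}
For \(d=2,3,4\) the thresholds in \eqref{eq:DR} are about \(1\), \(2.32\) and
\(3.56\), while those in \eqref{eq:threshold} are \(0\), \(1/2\) and \(1\). We
need neither reversibility nor any localization of the drift itself, and we
allow jumps and discrete observations. The threshold has a geometric meaning.
For \(d\ge3\), a path of duration \(T\) visits most cubes of side \(h\) when
\(Th^{d-2}\gg1\). White noise detects the details of \(b\) at scale \(h\) when
\(Th^{2\beta}\gg1\). Condition \eqref{eq:threshold} says that the path explores
every scale that white noise can see. We also prove that equivalence fails at
and below the threshold, and that it already fails on compositional classes of
the kind studied in \cite{sch-hie20,oga-koi24,nog-ogi26}.

The difficulty is that the design, namely the occupation measure of \(X\), is
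generated by the noise. Dalalyan and Rei{\ss}~\cite{dal-rei06,dal-rei07} deal
with this by completing the observed martingales with independent Brownian
motions. We use their idea, which is also related to the martingale embeddings
of Eldan, Mikulincer and Zhai~\cite{eld-etal20}. On its own, it makes the
large, coarse components of \(b\) pay for the fluctuations of the design at the
finest scale. For independent designs, Rei{\ss}~\cite{rei08} avoids this loss
by a triangular orthogonalization. That operation uses the whole design and
would destroy the martingale structure here. Our new ingredient is a
predictable substitute. We cut \([0,T]\) into intervals of lengths
\(T/2,T/4,\dots\), and on each interval we compensate, by a triangular
transformation, for the design errors of the earlier ones. Each scale of \(b\)
then pays only for the fluctuations at that scale.

The paper is restricted to bounded drifts and to additive noise with a Brownian
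part, as in the minimax submodel of \cite{nog-ogi26}. Section~\ref{sec:assumptions}
describes the experiments and Section~\ref{sec:main} states the results.
Sections~\ref{sec:proof-local}--\ref{sec:proof-lower} contain the proofs, and
\ref{app:triangular} supplies a matrix factorization.

\paragraph{Notation}
We write \(\abs{\cdot}\) for the Euclidean norm and \(\norminf{\cdot}\) for the
supremum norm. The norm \(\norm{u}_{C^\beta}\) is the sum of the supremum norms
of the derivatives of \(u\) up to order \(k=\lceil\beta\rceil-1\) and the
\((\beta-k)\)-H\"older seminorms of those of order \(k\). We set
\(\norm{P-P'}_{\TV}:=\sup_A\abs{P(A)-P'(A)}\), and \(\preceq\) is the usual
order on self-adjoint operators. The positive constants \(c,C\) may change from
line to line and never depend on \(T\), \(n\), \(\Delta\), \(b\) or the weight
\(w\) introduced below.

\section{Assumptions and definitions}\label{sec:assumptions}

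\subsection{Standing assumptions}

Fix \(\beta,K>0\) and a drift \(b_\circ\) with \(\norm{b_\circ}_{C^\beta}<K\).
The parameter space is
\[
\Theta:=\bigl\{b:\bbR^d\to\bbR^d:\ \norm{b}_{C^\beta}\le K,\
b=b_\circ\text{ outside }Q\bigr\}.
\]
By Girsanov's theorem, \eqref{eq:model} has a unique weak solution for each
\(b\in\Theta\). It is a strong Markov process. We denote its law by \(\bbP_b\),
its transition kernel by \(P_t^b\), and its usual filtration by \((\cF_t)\).

Ba\~nos and Kr\"uhner~\cite{ban-kru16} show that if \(u\) is progressively
measurable and \(\abs u\le K\), then \(\int_0^tu_s\,ds+W_t\) has a density
bounded by \(C(1+t^{-d/2})\), where \(C\) depends only on \(d\) and \(K\).
Applying this conditionally on \(J\) gives
\begin{equation}\label{eq:density}
P_t^b(x,dy)\le C(1+t^{-d/2})\,dy,\qquad t>0,\ x\in\bbR^d .
\end{equation}

The following condition is in force throughout.

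\begin{assumption}\label{asm:ergodic}
There are \(c_0,C_0>0\) such that, for every \(b\in\Theta\), the process has an
invariant density \(\mu_b\) with \(\mu_b\ge c_0\) on \(Q\), and
\[
\bbE_b\norm{P_t^b(X_s,\cdot)-\mu_b}_{\TV}\le C_0e^{-c_0t},\qquad s,t\ge0 .
\]
\end{assumption}

By \eqref{eq:density} we may also assume that \(\mu_b\le C_0\). A \emph{weight}
is a measurable function \(w:Q\to[c_0,C_0]\). Weights are always compared in
the supremum norm on \(Q\).

\begin{remark}
Suppose that \(\langle b_\circ(x),x\rangle\le-r\abs x\) for \(\abs x>2d\), and
that \(\bbE e^{r\abs\eta}<\infty\), for some \(r\in(0,1]\). Let \(J\) be zero,
or compound Poisson with standard Gaussian jumps. Then
Assumption~\ref{asm:ergodic} follows from the Lyapunov and minorization
estimates in \cite[Sections~6--7]{oga-koi24} and
\cite[Section~6 and the proof of Lemma~7.1]{nog-ogi26}.
\end{remark}

\subsection{Experiments and the Le Cam distance}

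Let \(\cE_T\) be the experiment of observing \((X_t)_{0\le t\le T}\), and
\(\cE_{n,\Delta}\) that of observing \((X_{k\Delta})_{0\le k\le n}\). For a
weight \(w\), let \(\cW_T(w)\) be the experiment of observing
\[
dZ(x)=\sqrt{w(x)}\,b(x)\,dx+T^{-1/2}\,dB(x),\qquad x\in Q,
\]
where \(dB\) is an \(\bbR^d\)-valued standard Gaussian white noise.

For experiments \(\cE=(P_b)\) and \(\cE'=(P_b')\) and a set
\(\Theta'\subset\Theta\), the deficiency is
\[
\delta(\cE,\cE';\Theta'):=\inf_M\sup_{b\in\Theta'}\norm{MP_b-P_b'}_{\TV},
\]
where \(M\) ranges over Markov kernels. The Le Cam distance
\(D(\cE,\cE';\Theta')\) is the larger of the two deficiencies. It satisfies the
triangle inequality, and it vanishes between an experiment and a sufficient
statistic \cite{lec-yan00}.

The Fisher information of \(\cE_T\) involves \(\mu_b\), so the weight \(w\)
must approximate \(\mu_b\). We therefore define
\[
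\Theta(w,\rho):=\{b\in\Theta:\norminf{\mu_b-w}\le\rho\},\qquad
\kappa_-:=\frac{d/2}{2\beta+d},\qquad\kappa_+:=\frac{\beta+1}{2\beta+d}.
\]
Note that \(\kappa_-<\kappa_+\) if and only if \(\beta>d/2-1\).

\section{Main results}\label{sec:main}

\subsection{Equivalence above the threshold}

\begin{theorem}\label{thm:local}
Let \(\beta>d/2-1\) and \(\kappa>\kappa_-\). There are \(c,C>0\) such that, for
every weight \(w\) and every \(T\ge2\),
\[
D\bigl(\cE_T,\cW_T(w);\Theta(w,T^{-\kappa})\bigr)\le CT^{-c}.
\]
\end{theorem}

A local result is useful only if the data can locate the neighbourhood. The
next proposition shows that they can.

\begin{proposition}\label{prop:attainable}
For every \(\beta>0\) and \(\kappa<\kappa_+\) there is a weight-valued
estimator \(\widehat\mu_T\), based on \((X_t)_{t\le T}\), such that
\[
\sup_{b\in\Theta}\bbP_b\bigl(\norminf{\widehat\mu_T-\mu_b}>T^{-\kappa}\bigr)
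\le C/T,\qquad T\ge2 .
\]
\end{proposition}

The two statements combine to give an equivalence over the whole of \(\Theta\).
The weight is learnt from a vanishing fraction of the path, and the rest of the
path is replaced by white noise.

\begin{theorem}\label{thm:global}
Let \(\beta>d/2-1\) and \(T_0=T^\vartheta\), where
\(\kappa_-/\kappa_+<\vartheta<1\). Let \(\mathcal H_T\) be the experiment in
which one observes \((X_t)_{t\le T_0}\) and then, conditionally on this
segment, \(\cW_{T-T_0}(\widehat\mu_{T_0})\). Then
\(D(\cE_T,\mathcal H_T;\Theta)\le CT^{-c}\).
\end{theorem}

\begin{remark}\label{rem:flux}
The parameter sets in Theorem~\ref{thm:local} need not shrink. If \(v\) is a
divergence-free vector field supported in \(Q\) and
\(b=b_\circ+v/\mu_{b_\circ}\) belongs to \(\Theta\), then
\(\mu_b=\mu_{b_\circ}\); see Section~\ref{sec:proof-global}. On this
infinite-dimensional family, \(\cE_T\) is globally equivalent to the single
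Gaussian shift \(\cW_T(\mu_{b_\circ})\) whenever \(\beta>d/2-1\).
\end{remark}

\subsection{Discrete observations}

\begin{theorem}\label{thm:discrete}
For every \(\beta>0\), \(n\ge1\) and \(\Delta\le1/2\),
\[
D(\cE_{n,\Delta},\cE_{n\Delta};\Theta)^2\le Cn\Delta
\Bigl(\Delta^{\beta\wedge1}
+\int\bigl(\abs z^2\wedge\Delta\log(1/\Delta)\bigr)\,\nu(dz)\Bigr).
\]
\end{theorem}

Whenever the right-hand side tends to zero, the equivalences of
Theorems~\ref{thm:local} and~\ref{thm:global} hold for discrete data. For a
Lipschitz drift and finitely many jumps per unit time, it suffices that
\(n\Delta^2\log(1/\Delta)\to0\). Up to the logarithm, this is the sampling
condition of \cite[Proposition~3.4]{nog-ogi26}. The integral tends to zero with
\(\Delta\) for every L\'evy measure, so infinite variation is covered at
sufficiently high frequency. We do not claim that this sampling condition is
necessary.

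\subsection{Optimality of the threshold}

For \(\gamma>0\), let \(\mathcal A^\gamma\) be the class of functions on \(Q\)
of the form
\[
f(x)=\sum_{l=1}^{2^d}g_l\Bigl(\sum_{i=1}^dh_{li}(x_i)\Bigr),\qquad
\norm{g_l}_{C^\gamma}\le1,\quad\norm{h_{li}}_{C^\gamma}\le1 .
\]
It is contained in a compositional class in the sense of \cite{sch-hie20}. For
\(\gamma\ge1\) the corresponding rate in \cite[Theorem~3.2]{nog-ogi26} is
\(T^{-2\gamma/(2\gamma+1)}\) up to logarithms, in every dimension.

\begin{theorem}\label{thm:lower}
Let \(0<\beta\le d/2-1\) and \(0<\gamma\le\sqrt{d/2-1}\). Let \(\Theta_T\)
consist of those \(b\in\Theta(\mu_{b_\circ},T^{-1/2}\log T)\) for which
\(b-b_\circ=f\mathbf e_1\) on \(Q\) with \(f\in\mathcal A^\gamma\), where
\(\mathbf e_1\) is the first coordinate vector. Then, for any weights \(w_T\),
\[
\liminf_{T\to\infty}\delta\bigl(\cE_T,\cW_T(w_T);\Theta_T\bigr)>0 .
\]
\end{theorem}

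The deficiency can only increase if the parameter set is enlarged or the path
is observed discretely. Hence, for \(\beta\le d/2-1\), equivalence fails on
\(\Theta(\mu_{b_\circ},T^{-\kappa})\) for every \(\kappa<1/2\) and under every
sampling scheme. Together with Theorem~\ref{thm:local}, this identifies
\eqref{eq:threshold} as the exact condition, including the boundary case.

For \(\beta=\gamma=1\), equivalence holds if \(d\le3\) and fails if \(d\ge4\),
with or without the compositional restriction. Thus, from dimension four on,
the agreement of rates found in \cite{oga-koi24,nog-ogi26} for Lipschitz
compositions does not come from an equivalence with white noise. For smoother
compositions our results leave open the range
\(\sqrt{d/2-1}<\gamma\le d/2-1\).

\section{Proof of Theorem~\ref{thm:local}}\label{sec:proof-local}

Put \(f:=b-b_\circ\), which vanishes outside \(Q\). The process \(J\) is
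determined by the jumps of \(X\), so
\[
Y_t:=X_t-X_0-J_t-\int_0^tb_\circ(X_s)\,ds
\]
is observed in \(\cE_T\). Under \(\bbP_b\) we have
\(dY_t=f(X_t)\,dt+dW_t\), and on \(\cF_T\),
\begin{equation}\label{eq:girsanov}
\frac{d\bbP_b}{d\bbP_{b_\circ}}
=\exp\Bigl(\int_0^Tf(X_{t-})\cdot dY_t-\frac12\int_0^T\abs{f(X_t)}^2dt\Bigr).
\end{equation}

\subsection{Fluctuations of the occupation measure}

\begin{lemma}\label{lem:occupation}
Fix \(A\ge1\). Let \(T\ge2\), let \(\mathsf c\) be a cube of side
\(h\in[T^{-A},1]\), let \(\varphi\) be measurable with
\(\abs\varphi\le\one_{\mathsf c}\), and let \(I\subset[0,T]\) be an interval of
length \(\tau\). With \(\bbP_b\)-probability at least \(1-CT^{-A}\),
\[
\Bigl\lvert\int_I\varphi(X_t)\,dt-\tau\int\varphi\mu_b\Bigr\rvert
\le C(\log T)^2\bigl(\sqrt{\tau h^{d+2}}+h^2\bigr).
\]
\end{lemma}

\begin{proof}
Let \(\ell:=1+(3A+1)c_0^{-1}\log T\). Divide \(I\) into consecutive blocks
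\((t_{k-1},t_k]\) with lengths in \([\ell,2\ell]\), or keep a single block if
\(\tau<\ell\). Let \(\xi_k\) and \(\chi_k\) be the integrals of
\(\varphi(X_t)\) and \(\one_{\mathsf c}(X_t)\) over the \(k\)-th block. By
\eqref{eq:density} and \(d\ge2\),
\[
\sup_x\int_0^{2\ell}P_t^b(x,\mathsf c)\,dt
\le\int_0^{2\ell}1\wedge Ch^d(1+t^{-d/2})\,dt\le\omega:=Ch^2\log T .
\]
Write \(\chi_k^p\) as \(p!\) times an integral over ordered times, and apply the
Markov property \(p-1\) times. This gives Kac's moment bound
\begin{equation}\label{eq:kac}
\bbE_b[\chi_k^p\mid\cF_s]\le p!\,\omega^{p-1}\,\bbE_b[\chi_k\mid\cF_s],
\qquad s\le t_{k-1},\ p\ge1 .
\end{equation}
In particular \(\bbE_be^{\chi_1/(2\omega)}\le2\). So the first block, together
with its centring term, contributes at most \(C\omega\log T\), except on an
event of probability \(2T^{-A}\).

For \(k\ge2\) put \(\bar\xi_k:=\bbE_b[\xi_k\mid\cF_{t_{k-2}}]\). By
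\eqref{eq:density}, \(\bbE_b[\chi_k\mid\cF_{t_{k-2}}]\le C\ell h^d\). Hence
\eqref{eq:kac} and \(\log x\le x-1\) give
\[
\log\bbE_b\bigl[e^{\lambda(\xi_k-\bar\xi_k)}\mid\cF_{t_{k-2}}\bigr]
\le C\lambda^2\omega\ell h^d,\qquad\abs\lambda\le(2\omega)^{-1}.
\]
The variables \(\xi_k-\bar\xi_k\) with even \(k\) are martingale differences,
and so are those with odd \(k\). By Chernoff's bound, both sums are at most
\(C(\sqrt{\tau h^d\omega\log T}+\omega\log T)\) in absolute value, except on an
event of probability \(CT^{-A}\). Finally, Assumption~\ref{asm:ergodic} yields
\[
\sum_{k\ge2}\bbE_b\Bigl\lvert\bar\xi_k-(t_k-t_{k-1})\int\varphi\mu_b\Bigr\rvert
\le CTe^{-c_0\ell}\le CT^{-3A}.
\]
By Markov's inequality, the sum of these absolute values exceeds \(h^2\) with
probability at most \(CT^{-A}\).
\end{proof}

\subsection{Completion to a Gaussian experiment}

The next lemma reduces equivalence to a control problem. We must reproduce the
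drift by predictable linear measurements whose total information stays within a
fixed budget and nearly exhausts it.

\begin{lemma}\label{lem:completion}
Let \(V\) be a finite-dimensional Euclidean space, and let
\(\theta=\theta(b)\in V\) for \(b\in\Theta'\). Let \(\Phi_t:V\to\bbR^d\) be a
predictable process of linear maps such that, for every path,
\[
\Gamma:=\int_0^T\Phi_t^*\Phi_t\,dt\preceq T\,\Id .
\]
Let \(a_t\in\bbR^d\) be predictable with \(\int_0^T\abs{a_t}^2dt\) bounded, and
let \(\widehat\theta\in V\) be a bounded statistic. Suppose that \(\Phi\),
\(a\) and \(\widehat\theta\) do not depend on \(b\), and put
\[
\mathcal K_b:=\int_0^T\abs{f(X_t)-a_t-\Phi_t\theta}^2dt
+\bigl\langle(T\,\Id-\Gamma)(\theta-\widehat\theta),\theta-\widehat\theta\bigr\rangle .
\]
Then, for every \(\varepsilon\in(0,1]\), the Le Cam distance on \(\Theta'\)
between \(\cE_T\) and the Gaussian shift \(N(\theta(b),T^{-1}\Id)\) is at most
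\(\sup_{b\in\Theta'}\bbP_b(\mathcal K_b>\varepsilon^2)+2\varepsilon\).
\end{lemma}

\begin{proof}
After time \(T\), append to the data an independent standard Wiener process
\((Y'_s)_{s\le1}\) in \(V\). This does not change the experiment, and we keep
the notation \(\bbP_b\). Let \(H:=(T\,\Id-\Gamma)^{1/2}\). For any
\(\theta\in V\), let \(\widetilde\bbP_\theta\) be the Girsanov transform of
\(\bbP_{b_\circ}\) under which \(Y\) has drift \(a_t+\Phi_t\theta\) and \(Y'\)
has drift \(H(\theta-\widehat\theta)\). The integrated squared drifts are
bounded, so Novikov's condition holds. Since \(\Gamma+H^2=T\,\Id\),
\begin{gather*}
\frac{d\widetilde\bbP_\theta}{d\widetilde\bbP_0}
=\exp\Bigl(\langle\theta,S\rangle-\frac T2\norm\theta^2\Bigr),\\
S:=\int_0^T\Phi_t^*(dY_t-a_t\,dt)+H(Y_1'+H\widehat\theta).
\end{gather*}
This density has expectation one for all \(\theta\in V\), so
\(S\sim N(0,T\,\Id)\) under \(\widetilde\bbP_0\). Therefore \(S/T\) is
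sufficient for \((\widetilde\bbP_\theta)\) and has law
\(N(\theta,T^{-1}\Id)\) under \(\widetilde\bbP_\theta\).

It remains to compare \(\bbP_b\) with \(\widetilde\bbP_{\theta(b)}\). By
\eqref{eq:girsanov}, their likelihood ratio is \(\exp(M-\mathcal K_b/2)\),
where \(M\) is the terminal value of a continuous \(\bbP_b\)-martingale with
total quadratic variation \(\mathcal K_b\). Stopping this martingale when its
quadratic variation exceeds \(\varepsilon^2\), we obtain
\[
\norm{\bbP_b-\widetilde\bbP_{\theta(b)}}_{\TV}
=\bbE_b\bigl(1-e^{M-\mathcal K_b/2}\bigr)_+
\le\bbP_b(\mathcal K_b>\varepsilon^2)+\varepsilon+\varepsilon^2/2 .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:local}}\label{sec:construction}

We may assume that \(T\) is large. In this subsection \(x\lesssim y\) means
\(x\le C(\log T)^Cy\). Fix \(b\in\Theta(w,T^{-\kappa})\).

\paragraph{Step 1: Scales and time intervals}
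Let \(V_j\) be the space of \(\bbR^d\)-valued functions that vanish outside
\(Q\) and are polynomials of degree less than \(\beta\) on each dyadic subcube
of side \(2^{-j}\). These spaces increase with \(j\). We use the inner product
\(\langle u,v\rangle:=\int_Qu\cdot v\,w\), with norm \(\norm\cdot\) and
orthogonal projections \(\Pi_j\) onto \(V_j\), and we set \(\Pi_{-1}:=0\). The
projections act cube by cube and \(w\) is bounded above and below. Hence
equivalence of norms on polynomials and Taylor's formula give
\begin{equation}\label{eq:approx}
\norminf{\Pi_ju}\le C\norminf u,\qquad\norminf{f-\Pi_jf}\le C2^{-j\beta}.
\end{equation}

Since \(\beta>d/2-1\), we can fix \(\alpha\) with \(d-2<\alpha<2\beta\). Put
\(T_r:=2^{-r}T\), and let \(R\) be the largest \(r\) with
\(T_r\ge T^{\beta/(2\beta+d)}\). For \(1\le r\le R\) define
\[
I_r:=(T-2T_r,\,T-T_r],\qquad j_r:=\lfloor\alpha^{-1}\log_2T_r\rfloor,
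\]
and let \(I_{R+1}:=(T-T_R,T]\). Finally, set
\[
j_*:=\Bigl\lfloor\frac{\log_2T}{2\beta+d}\Bigr\rfloor\le j_1,\qquad
s_T:=2^{-j_*\beta}\asymp T^{-\beta/(2\beta+d)} .
\]
These choices give, for all \(r\le R\),
\begin{equation}\label{eq:choices}
2^{j_r(d-2)}/T_r\le T^{-c},\qquad T_r2^{-2\beta j_r}\le CT^{-c},\qquad
T_Rs_T^2\le CT^{-c}.
\end{equation}
We shall apply Lemma~\ref{lem:completion} with \(V:=V_{j_1}\) and
\(\theta:=\Pi_{j_1}f\).

\paragraph{Step 2: Empirical Gram operators}
On each dyadic cube of side \(2^{-j}\), choose a Lebesgue-orthonormal basis of
the polynomials in question. It has a fixed number of elements \(\psi\), and
\(\norminf\psi\le C2^{jd/2}\). Apply Lemma~\ref{lem:occupation}, with \(A\)
large, to the suitably normalized products \(\psi\cdot\psi'\), and take a union
bound. We obtain an event of probability at least \(1-C/T\) on which
\begin{equation}\label{eq:gram}
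\Bigl\lvert\frac1{T_r}\int_{I_r}\abs{u(X_t)}^2dt-\int_Q\abs u^2\mu_b\Bigr\rvert
\lesssim\Bigl(\frac{2^{j(d-2)}}{T_r}\Bigr)^{1/2}\int_Q\abs u^2
\end{equation}
for all \(r\le R\), \(j\le j_r\) and \(u\in V_j\). Here we used that each
integral in \eqref{eq:gram} is a sum over cubes.

Define the self-adjoint operator \(E_r\) on \(V_{j_r}\) by
\[
\langle(\Id+E_r)u,v\rangle=\frac1{T_r}\int_{I_r}u(X_t)\cdot v(X_t)\,dt .
\]
By \eqref{eq:gram}, \eqref{eq:choices} and
\(\norminf{\mu_b-w}\le T^{-\kappa}\),
\begin{equation}\label{eq:E}
\norm{\Pi_jE_r\Pi_j}\lesssim\delta_{r,j}
:=\Bigl(\frac{2^{j(d-2)}}{T_r}\Bigr)^{1/2}+T^{-\kappa}\le2T^{-c},
\qquad j\le j_r .
\end{equation}

\paragraph{Step 3: A pilot estimator}
Let \(\widehat f\) minimize
\[
\int_{I_1}\abs{u(X_t)}^2dt-2\int_{I_1}u(X_{t-})\cdot dY_t
\]
over \(u\in V_{j_*}\). Put \(\widehat f:=0\) if the minimizer does not exist
uniquely or its supremum norm exceeds \(T\). Let \(f_*\in V_{j_*}\) be a
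piecewise Taylor polynomial of \(f\), so that \(\norminf{f-f_*}\le Cs_T\).

On a cube of side \(2^{-j_*}\), the coefficients of the minimizer minus \(f_*\)
in the basis \((\psi)\) solve a linear system. Under \eqref{eq:gram} its matrix
has eigenvalues in \([cT,CT]\). Its right-hand side has the entries
\[
\int_{I_1}\psi(X_t)\cdot(f-f_*)(X_t)\,dt+\int_{I_1}\psi(X_{t-})\cdot dW_t .
\]
By the Cauchy--Schwarz inequality and \eqref{eq:gram}, the first term is at
most \(CT2^{-j_*d/2}s_T\) in absolute value. Under \eqref{eq:gram} the second
term has quadratic variation at most \(CT\). The exponential inequality for
continuous martingales then bounds it by \(C\sqrt{T\log T}\), simultaneously
for all \(\psi\), outside a further event of probability \(C/T\). Thus there is
an event \(\Omega_T\), with \(\bbP_b(\Omega_T)\ge1-C/T\), on which
\eqref{eq:gram} holds and
\[
\norminf{\widehat f-f}\lesssim s_T+2^{j_*d/2}T^{-1/2}\lesssim s_T .
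\]
Put \(g:=\theta-\widehat f\in V\). On \(\Omega_T\),
\begin{equation}\label{eq:g}
\norminf{g-\Pi_jg}\lesssim s_T\wedge2^{-j\beta},\qquad-1\le j\le j_1 .
\end{equation}
Indeed, \(g-\Pi_jg=\Pi_{j_1}f-\Pi_jf\) for \(j\ge j_*\), while
\(\norminf{g-\Pi_jg}\le C\norminf g\) for \(j<j_*\).

\paragraph{Step 4: The feedback}
If \(\norm{E_r}\le(4(j_r+1))^{-2}\), let \(U_r\) be the operator on \(V_{j_r}\)
that Lemma~\ref{lem:triangular} associates with \(E_r\). Otherwise let
\(U_r:=\Id\). On \(\Omega_T\) the first case applies, and by \eqref{eq:E},
\begin{equation}\label{eq:U}
U_r^*U_r=\Id-E_r,\qquad U_rV_j\subset V_j,\qquad
\norm{(U_r-\Id)\Pi_j}\lesssim\delta_{r,j}\quad(j\le j_r).
\end{equation}
With the convention \(j_{R+1}:=-1\), define
\[
A_1:=\Id,\qquad A_{r+1}:=\Pi_{j_{r+1}}U_rA_r\quad(1\le r\le R).
\]
The operator \(A_r\) maps \(V\) into \(V_{j_r}\) and is known at the left
endpoint of \(I_r\), and \(A_{R+1}=0\). For \(t\in I_r\) put
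\(\Phi_t^0u:=(A_ru)(X_{t-})\). Set \(\Phi_t:=\Phi_t^0\) as long as
\(\int_0^t(\Phi^0_s)^*\Phi^0_s\,ds\preceq T\,\Id\), and \(\Phi_t:=0\)
afterwards. Finally, let
\[
\widehat\theta:=\widehat f,\qquad
a_t:=\bigl(\widehat f(X_{t-})-\Phi_t\widehat f\bigr)\one_{\{t>T/2\}} .
\]
These objects satisfy the hypotheses of Lemma~\ref{lem:completion}.

For the rest of the proof we work on \(\Omega_T\). For \(u\in V\), the identity
\(\Id+E_r=2\,\Id-U_r^*U_r\) and \(T_r=2T_{r+1}\) give
\begin{align*}
\int_{I_r}\abs{\Phi_t^0u}^2dt
&=2T_r\norm{A_ru}^2-T_r\norm{U_rA_ru}^2\\
&=2T_r\norm{A_ru}^2-2T_{r+1}\norm{A_{r+1}u}^2
-T_r\norm{(\Id-\Pi_{j_{r+1}})U_rA_ru}^2 .
\end{align*}
The sum over \(r\) telescopes, and \(2T_1=T\). Hence the budget is never
exceeded, so that \(\Phi=\Phi^0\), and
\begin{equation}\label{eq:leftover}
\langle(T\,\Id-\Gamma)u,u\rangle
=\sum_{r=1}^RT_r\norm{(\Id-\Pi_{j_{r+1}})U_rA_ru}^2 .
\end{equation}

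\paragraph{Step 5: The cost of the feedback}
We claim that, for all \(r\le R\),
\begin{equation}\label{eq:key}
\sqrt{T_r}\,\bigl(\norm{A_rg-g}+\norm{U_rA_rg-g}\bigr)\lesssim T^{-c}.
\end{equation}
Write \(g=\sum_{j=0}^{j_1}g_j\) with \(g_j:=(\Pi_j-\Pi_{j-1})g\in V_j\). By
\eqref{eq:g}, \(\norm{g_j}\lesssim s_T\wedge2^{-j\beta}\).

Let \(j\le j_r\). The operators \(U_1,\dots,U_r\) leave \(V_j\) invariant, and
the projections \(\Pi_{j_2},\dots,\Pi_{j_r}\) act on it as the identity. On
\(V_j\), each \(U_s\) with \(s\le r\) differs from the identity by
\(\lesssim\delta_{s,j}\le\delta_{r,j}\), and there are at most \(\log_2T\) such
factors. Therefore
\[
\norm{A_rg_j-g_j}+\norm{U_rA_rg_j-g_j}\lesssim\delta_{r,j}\norm{g_j}.
\]
This is where triangularity matters: only the fluctuation at level \(j\)
appears. For \(j>j_r\) we use \(\norm{A_r}\le2\) and \(\norm{U_rA_r}\le2\),
which follow from \eqref{eq:U} and \eqref{eq:E}. The left-hand side of
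\eqref{eq:key} is thus
\begin{align*}
&\lesssim\sum_{j\le j_r}\bigl(2^{j(d/2-1)}+T^{1/2-\kappa}\bigr)
\bigl(s_T\wedge2^{-j\beta}\bigr)+\sqrt{T_r}\,2^{-j_r\beta}\\
&\lesssim2^{-j_*(\beta+1-d/2)}+T^{\kappa_--\kappa}+\sqrt{T_r}\,2^{-j_r\beta},
\end{align*}
where we used \(T^{1/2}s_T\asymp T^{\kappa_-}\). The three terms are
\(O(T^{-c})\) by \(\beta>d/2-1\), \(\kappa>\kappa_-\) and \eqref{eq:choices},
respectively. This proves \eqref{eq:key}.

\paragraph{Step 6: Conclusion}
We bound \(\mathcal K_b\). The discrepancy \(f(X_t)-a_t-\Phi_t\theta\) is, for
almost every \(t\), the value at \(X_t\) of the function
\[
\begin{cases}
f-\theta&\text{on }I_1,\\
(f-\theta)+(g-\Pi_{j_r}g)+\Pi_{j_r}(g-A_rg)&\text{on }I_r,\ 2\le r\le R,\\
f-\widehat f&\text{on }I_{R+1}.
\end{cases}
\]
On \(I_r\) with \(r\le R\), the functions \(f-\theta\) and \(g-\Pi_{j_r}g\) are
\(\lesssim2^{-j_r\beta}\) in supremum norm. The function
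\(\Pi_{j_r}(g-A_rg)\) lies in \(V_{j_r}\), so by \eqref{eq:E} its square has
time integral at most \(2T_r\norm{g-A_rg}^2\). The interval \(I_{R+1}\)
contributes \(\lesssim T_Rs_T^2\). By \eqref{eq:leftover}, the remaining part
of \(\mathcal K_b\) is at most
\[
2\sum_{r=1}^RT_r\bigl(\norm{U_rA_rg-g}^2+\norm{g-\Pi_{j_{r+1}}g}^2\bigr).
\]
Now \eqref{eq:choices}, \eqref{eq:g} and \eqref{eq:key} show that
\(\mathcal K_b\le CT^{-c}\) on \(\Omega_T\).

By Lemma~\ref{lem:completion}, \(\cE_T\) is within \(CT^{-c}\) of the shift
\(N(\theta,T^{-1}\Id)\) on \(V\). By sufficiency, this shift is equivalent to
the white noise model with signal \(\sqrt w\,(b_\circ+\theta)\). That model
differs from \(\cW_T(w)\) in total variation by at most
\(\sqrt T\norm{f-\theta}\le CT^{-c}\). \qed

\section{Proofs of Proposition~\ref{prop:attainable} and
Theorem~\ref{thm:global}}\label{sec:proof-global}

\begin{lemma}\label{lem:invariant}
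For every \(s<\beta+1\), \(\sup_{b\in\Theta}\norm{\mu_b}_{C^s}<\infty\). If
\(b,b'\in\Theta\) and \(\norminf{b-b'}\le\varepsilon\le1/2\), then
\(\norminf{\mu_b-\mu_{b'}}\le C\varepsilon\sqrt{\log(1/\varepsilon)}\).
\end{lemma}

\begin{proof}
Let \(q_t\) be the density of \(W_t+J_t\). For \(\varphi\in C_c^\infty\), apply
It\^o's formula to \(u\mapsto\int\varphi(X_u+y)q_{t-u}(y)\,dy\). This shows
that, if \(X_0\) has a density \(\rho_0\), then the density \(\rho_t\) of
\(X_t\) satisfies
\begin{equation}\label{eq:duhamel}
\rho_t=q_t*\rho_0-\sum_{i=1}^d\int_0^t\partial_iq_u*(b^i\rho_{t-u})\,du .
\end{equation}
In particular this holds with \(\rho_t\equiv\mu_b\). The function \(q_u\) is a
Gaussian kernel convolved with a probability measure. Hence the usual heat
kernel estimates apply: for \(u\le1\) and \(0\le s\le s'<s+1\),
\[
\norm{\partial_iq_u*v}_{C^{s'}}\le Cu^{-(1+s'-s)/2}\norm v_{C^s},
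\]
where \(C^0\) is read as \(L^\infty\). The right-hand side is integrable in
\(u\), and \(q_1*\mu_b\) is bounded in every H\"older norm. So a bound on
\(\mu_b\) in \(C^s\) with \(s\le\beta\) gives a bound in \(C^{s'}\) for every
\(s'<s+1\). Starting from \(\mu_b\le C_0\), finitely many iterations prove the
first claim.

Girsanov's theorem and Pinsker's inequality show that the laws of \(X_t\) under
\(b\) and \(b'\) differ by at most \(\varepsilon\sqrt t\) in total variation.
With Assumption~\ref{asm:ergodic} and \(t=c_0^{-1}\log(1/\varepsilon)\), this
gives \(\norm{\mu_b-\mu_{b'}}_{L^1}\le C\varepsilon\sqrt{\log(1/\varepsilon)}\).
Subtracting the two versions of \eqref{eq:duhamel}, we get, for \(t\le1\),
\[
\norminf{\mu_b-\mu_{b'}}\le Ct^{-d/2}\norm{\mu_b-\mu_{b'}}_{L^1}
+C\sqrt t\,\bigl(\norminf{\mu_b-\mu_{b'}}+\varepsilon\bigr).
\]
A small fixed \(t\) proves the second claim.
\end{proof}

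This also justifies Remark~\ref{rem:flux}. For the drifts there, the constant
curve \(\rho_t\equiv\mu_{b_\circ}\) solves \eqref{eq:duhamel}, because
\(b\mu_{b_\circ}\) and \(b_\circ\mu_{b_\circ}\) have the same divergence. Since
\(\norm{\partial_iq_u}_{L^1}\le Cu^{-1/2}\), solutions of \eqref{eq:duhamel}
that are bounded in \(L^1\) are unique. So \(\mu_{b_\circ}\) is invariant.

\begin{proof}[Proof of Proposition~\ref{prop:attainable}]
Let \(h:=2^{-j_*}\asymp T^{-1/(2\beta+d)}\). Let \((\psi)\) be a
Lebesgue-orthonormal basis, chosen cube by cube, of the scalar piecewise
polynomials of degree less than \(\beta+1\) on the dyadic subcubes of side
\(h\). Define \(\widehat\mu_T\) by truncating
\(\sum_\psi\psi\,T^{-1}\int_0^T\psi(X_t)\,dt\) to \([c_0,C_0]\). By
Lemmas~\ref{lem:occupation} and~\ref{lem:invariant}, for every \(s<\beta+1\),
\[
\norminf{\widehat\mu_T-\mu_b}\le Ch^s
+C(\log T)^2\Bigl(\sqrt{h^{2-d}/T}+h^{2-d}/T\Bigr)
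\]
with probability at least \(1-C/T\). Since \(h^{2-d}/T\le T^{-2\kappa_+}\), the
claim follows by taking \(s\) close to \(\beta+1\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
Choose \(\kappa\) with \(\kappa_-<\kappa<\vartheta\kappa_+\). By
Proposition~\ref{prop:attainable},
\(\norminf{\widehat\mu_{T_0}-\mu_b}\le T^{-\kappa}\) outside an event of
probability \(C/T_0\). Leave the law of the path on \([0,T_0]\) unchanged. On
\((T_0,T]\), carry out the construction of Section~\ref{sec:construction} with
horizon \(T-T_0\) and weight \(w=\widehat\mu_{T_0}\). This construction depends
measurably on \(w\).

Apply the first part of the proof of Lemma~\ref{lem:completion} conditionally
on \(\cF_{T_0}\). In the modified experiment, the initial segment and \(S\)
together are sufficient, and given the segment, \(S/(T-T_0)\) has law
\(N(\theta,(T-T_0)^{-1}\Id)\). As in Step~6, this experiment is within
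\(CT^{-c}\) of \(\mathcal H_T\).

Lemma~\ref{lem:occupation} holds on every subinterval of \([0,T]\), and neither
\eqref{eq:gram} nor the pilot estimator involves \(w\). Thus
\(\bbP_b(\Omega_T)\ge1-C/T\) as before. All later estimates are pathwise, and
they hold on the intersection of \(\Omega_T\) with
\(\{\norminf{\widehat\mu_{T_0}-\mu_b}\le T^{-\kappa}\}\). The second part of
the proof of Lemma~\ref{lem:completion} now shows that the modified experiment
is within \(CT^{-c}\) of \(\cE_T\).
\end{proof}

\section{Proof of Theorem~\ref{thm:discrete}}\label{sec:proof-discrete}

Only the deficiency of \(\cE_{n,\Delta}\) with respect to \(\cE_{n\Delta}\) has
to be bounded. As in Milstein and Nussbaum~\cite{mil-nus98}, we first pass to
an Euler scheme. Let \(\bar\bbP_b\) be the law of the process whose drift on
\((k\Delta,(k+1)\Delta]\) is \(b(X_{k\Delta})\). For \(t\le1\) we have
\(\bbE(\abs{W_t+J_t}^2\wedge1)\le Ct\). By Girsanov's theorem and Jensen's
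inequality,
\[
\mathrm{KL}(\bar\bbP_b,\bbP_b)
=\frac12\sum_{k=0}^{n-1}\int_{k\Delta}^{(k+1)\Delta}
\bar\bbE_b\abs{b(X_t)-b(X_{k\Delta})}^2dt\le Cn\Delta\,\Delta^{\beta\wedge1}.
\]
By Pinsker's inequality, we may replace \(\bbP_b\) by \(\bar\bbP_b\) in both
experiments. For \((\bar\bbP_b)\) the values \((X_{k\Delta},J_{k\Delta})_{k\le n}\)
are sufficient. It remains to simulate the increments of \(J\) from the
discrete observations of \(X\).

Let \(\ell^2:=4\log(1/\Delta)\). Choose a constant vector \(m\) such that
\(J_\Delta-m\) is the compensated sum of the jumps of size at most
\(\ell\sqrt\Delta\) plus the sum of the larger jumps. Then
\(\zeta:=(J_\Delta-m)/\sqrt\Delta\) satisfies
\begin{equation}\label{eq:zeta}
\bbE(\abs\zeta^2\wedge\ell^2)\le\int(\abs z^2\wedge\ell^2\Delta)\,\nu(dz).
\end{equation}
Given \(X_{k\Delta}\), the observed variable
\(y:=(X_{(k+1)\Delta}-X_{k\Delta}-m)/\sqrt\Delta\) has the form
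\(\lambda+\xi+\zeta\). Here \(\xi\sim N(0,I_d)\) is independent of \(\zeta\),
and \(\lambda:=\sqrt\Delta\,b(X_{k\Delta})\). Let
\(\pi_y(dz)\propto e^{-\abs{y-z}^2/2}\,\bbP(\zeta\in dz)\). Given all discrete
observations, the normalized increments of \(J\) are independent with laws
\(\pi_{y-\lambda}\). We draw them from \(\pi_y\) instead, which does not
involve \(b\).

The laws \(\pi_y\) form an exponential family with natural parameter \(y\). Let
\(v(y)\) be the trace of the covariance matrix of \(\pi_y\). Taylor's formula
for the cumulant function gives
\begin{align*}
\bbE\,\mathrm{KL}(\pi_{y-\lambda},\pi_y)
&\le\abs\lambda^2\sup_{\abs u\le\abs\lambda}\bbE\,v(\xi+\zeta+u)\\
&=\abs\lambda^2\sup_{\abs u\le\abs\lambda}
\bbE\bigl[v(\xi+\zeta)e^{u\cdot\xi-\abs u^2/2}\bigr].
\end{align*}
Now \(v(\xi+\zeta)\) is also the trace of the conditional covariance of \(\xi\)
given \(\xi+\zeta\), so it is bounded in \(L^2\). Split the last expectation at
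\(\abs\xi=\Delta^{-1/2}\), and use \(\abs u\le K\sqrt\Delta\) and the
Cauchy--Schwarz inequality. It is then at most
\(C\,\bbE v(\xi+\zeta)+C\Delta\).

Finally, \(\bbE v(\xi+\zeta)\le\bbE\abs{\xi-\widehat\xi}^2\) for
\(\widehat\xi:=(\xi+\zeta)\one_{\{\abs{\xi+\zeta}\le2\ell\}}\), and
\[
\abs{\xi-\widehat\xi}^2\le9(\abs\zeta^2\wedge\ell^2)
+9\abs\xi^2\one_{\{\abs\xi>\ell\}} .
\]
The last term has expectation at most \(C\Delta\). We use \eqref{eq:zeta}, sum
the Kullback--Leibler divergences over the \(n\) steps, and apply Pinsker's
inequality. This proves the theorem. \qed

\section{Proof of Theorem~\ref{thm:lower}}\label{sec:proof-lower}

Following the general strategy of Brown and Zhang~\cite{bro-zha98}, we exhibit
a Bayesian decision problem in which white noise does strictly better than the
path. It involves constants \(L\ge1\) and \(p,\lambda\in(0,1]\), which will be
chosen in this order. The constants \(c,C\) do not depend on them. Note that
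\(d\ge3\).

\paragraph{Step 1: The prior}
Let \(m:=\lceil(T/p)^{1/(d-2)}\rceil\), \(h:=1/m\), \(M:=m^d\) and
\(a:=\lambda T^{-1/2}\). Fix a nonzero \(\phi\in C_c^\infty((0,1))\) with
\(0\le\phi\le1\). For \(k\in\{0,\dots,m-1\}^d\) put
\(\phi_k(x):=\prod_{i=1}^d\sin\phi(mx_i-k_i)\). This function is supported in
the \(k\)-th subcube of side \(h\). Let \(s_i(u)\), for \(1\le i\le d\) and
\(0\le u<m\), be independent uniform signs, and define
\[
\sigma_k:=\prod_{i=1}^ds_i(k_i),\qquad
f_\sigma:=a\sum_k\sigma_k\phi_k,\qquad b_\sigma:=b_\circ+f_\sigma\mathbf e_1 .
\]
The law \(\pi\) of \(\sigma\) is invariant under \(\sigma\mapsto-\sigma\). For
\(u,v\in\bbR^M\) it satisfies
\begin{equation}\label{eq:isotropy}
\bbE_\pi\langle u,\sigma\rangle\langle v,\sigma\rangle=\langle u,v\rangle,
\qquad\bbE_\pi\langle u,\sigma\rangle^4\le9^d\abs u^4 .
\end{equation}
The second relation is Bonami's inequality for polynomials of degree \(d\) in
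independent signs \cite[Section~9.1]{odo14}.

We check that \(b_\sigma\in\Theta_T\) when \(\lambda/\sqrt p\) is small and
\(T\) is large. First,
\(\norm{f_\sigma}_{C^\beta}\le Cam^{d/2-1}\le C\lambda/\sqrt p\), so
\(b_\sigma\in\Theta\). Second, \(\norminf{f_\sigma}\le T^{-1/2}\), so
Lemma~\ref{lem:invariant} gives the required bound on the invariant density.
Third, with \(\vartheta_i(x):=\sum_us_i(u)\phi(mx-u)\),
\[
f_\sigma(x)=a\prod_{i=1}^d\sin\vartheta_i(x_i)
=\frac a{2^d}\sum_{\epsilon\in\{\pm1\}^d}\epsilon_1\cdots\epsilon_d
\cos\Bigl(\sum_{i=1}^d\epsilon_i\vartheta_i(x_i)-\frac{d\pi}2\Bigr).
\]
Take the inner functions \(\varrho\,\epsilon_i\vartheta_i\), where
\(\varrho:=cm^{-\gamma}\) is chosen so that their \(C^\gamma\) norms are at
most one. The outer functions are then
\(u\mapsto\pm a2^{-d}\cos(u/\varrho-d\pi/2)\), with \(C^\gamma\) norms at most
\(Cam^{\gamma^2}\le C\lambda/\sqrt p\). Hence \(f_\sigma\in\mathcal A^\gamma\).

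An action is a vector \(\widehat\sigma\in\{\pm1\}^M\). Its payoff is
\(\psi_L(H)\), where
\[
H:=M^{-1/2}\langle\widehat\sigma,\sigma\rangle,\qquad
\psi_L(x):=(-L)\vee(x\wedge L).
\]

\paragraph{Step 2: The payoff in white noise}
Subtract the known signal of \(b_\circ\), and integrate the first coordinate of
the observation against \(\sqrt{w_T}\,\phi_k\). After normalization, this gives
independent variables \(N(\sigma_k\lambda_k,1)\) with
\(c\lambda\le\sqrt M\lambda_k\le C\lambda\). Let \(\widehat\sigma_k\) be their
signs. Then the \(\widehat\sigma_k\sigma_k\) are independent signs,
\(\bbE H\ge c\lambda\), and \(H-\bbE H\) converges in law to
\(\xi\sim N(0,1)\). The function \(\psi_L\) is odd, nondecreasing, bounded and
Lipschitz, and \(L\ge1\). Therefore
\begin{equation}\label{eq:payoff-wn}
\liminf_{T\to\infty}\bbE\psi_L(H)\ge\bbE\psi_L(c\lambda+\xi)\ge c_1\lambda,
\end{equation}
where \(c_1>0\) does not depend on \(L,p,\lambda\).

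\paragraph{Step 3: The path visits few cubes}
By Doob's inequality, there is \(\varepsilon\in(0,1)\), independent of \(h\),
with the following property. From any starting point, \(X\) stays within
distance \(h\) of that point for time \(\varepsilon h^2\) with probability at
least \(1/2\). Apply the strong Markov property at the hitting time of a closed
subcube. The expected time spent in its \(h\)-neighbourhood before \(T+1\) is
at least \(\varepsilon h^2/2\) times the probability that the subcube is hit
before \(T\). These neighbourhoods overlap at most \(4^d\) times. Hence the
number \(N_T\) of subcubes hit before \(T\) satisfies
\begin{equation}\label{eq:visits}
\bbE_{b_\circ}N_T/M\le CTh^{d-2}\le Cp .
\end{equation}

\paragraph{Step 4: The payoff from the path}
Put \(S_k:=a\int_0^T\phi_k(X_{t-})\,dY_t^1\). Then
\(\bbE_{b_\circ}\abs S^2\le\lambda^2\), and \(S\) has at most \(N_T\) nonzero
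coordinates. By \eqref{eq:girsanov}, the density \(\Lambda_\sigma\) of
\(\bbP_{b_\sigma}\) with respect to \(\bbP_{b_\circ}\) is the stochastic
exponential of the martingale with terminal value \(\langle S,\sigma\rangle\).
The quadratic variation of this martingale grows at rate at most \(a^2\). The
It\^o isometry therefore gives
\begin{equation}\label{eq:linearization}
\bbE_{b_\circ}\bigl(\Lambda_\sigma-1-\langle S,\sigma\rangle\bigr)^2
\le\lambda^2(e^{\lambda^2}-1)\le2\lambda^4 .
\end{equation}

Let \(\widehat\sigma\) be any randomized rule in \(\cE_T\). Its Bayes payoff is
\(\bbE_{b_\circ}\bbE_\pi[\psi_L(H)\Lambda_\sigma]\), and in this expectation
\(\sigma\) is independent of \((\widehat\sigma,S)\). By symmetry,
\(\bbE_\pi\psi_L(H)=0\), and by \eqref{eq:isotropy},
\(\bbE_\pi\psi_L(H)^2\le1\). Since \(\abs{H-\psi_L(H)}\le H^2/L\),
\eqref{eq:isotropy} also gives
\[
\bbE_\pi\bigl[\psi_L(H)\langle S,\sigma\rangle\bigr]
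\le\frac{\langle\widehat\sigma,S\rangle}{\sqrt M}+\frac{3^d}L\abs S
\le\Bigl(\sqrt{N_T/M}+\frac{3^d}L\Bigr)\abs S .
\]
By \eqref{eq:visits}, \eqref{eq:linearization} and the Cauchy--Schwarz
inequality, the Bayes payoff is at most
\[
\lambda\bigl(C\sqrt p+3^d/L+\sqrt2\,\lambda\bigr).
\]
Choose \(L\) large, then \(p\) small, and then \(\lambda\) small, so that this
is at most \(c_1\lambda/2\) and Step~1 applies. The payoff takes values in
\([-L,L]\). A kernel from \(\cE_T\) to \(\cW_T(w_T)\) with error \(\delta\)
would therefore reproduce the payoff \eqref{eq:payoff-wn} up to \(2L\delta\).
We conclude that
\[
\liminf_{T\to\infty}\delta\bigl(\cE_T,\cW_T(w_T);\Theta_T\bigr)
\ge\frac{c_1\lambda}{4L}>0 .
\]
This proves the theorem. \qed

\appendix
\renewcommand{\thetheorem}{\Alph{section}.\arabic{theorem}}

\section{A triangular factorization}\label{app:triangular}

We record a perturbation bound for the block Cholesky factorization, in the
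form used in \eqref{eq:U}.

\begin{lemma}\label{lem:triangular}
Let \(V_0\subset\dots\subset V_k\) be Euclidean spaces with orthogonal
projections \(\Pi_j\), and let \(N:=k+1\). Let \(E\) be self-adjoint on \(V_k\)
with \(\norm E\le(4N)^{-2}\). Then there is an operator \(U\) on \(V_k\),
depending continuously on \(E\), such that \(U^*U=\Id-E\) and, for all
\(j\le k\),
\[
UV_j\subset V_j,\qquad\norm{(U-\Id)\Pi_j}\le2N\norm{\Pi_jE\Pi_j}.
\]
\end{lemma}

\begin{proof}
Let \(D_j:=\Pi_j-\Pi_{j-1}\), with \(\Pi_{-1}=0\). For self-adjoint \(S\) put
\[
\mathcal T(S):=\sum_{j=0}^k\bigl(\Pi_{j-1}+\tfrac12D_j\bigr)SD_j .
\]
This operator leaves every \(V_j\) invariant, and
\[
\mathcal T(S)+\mathcal T(S)^*=S,\qquad\norm{\mathcal T(S)}\le N\norm S,\qquad
\mathcal T(S)\Pi_j=\mathcal T(\Pi_jS\Pi_j).
\]
The map \(H\mapsto-\mathcal T(E+H^*H)\) sends the ball \(\norm H\le(8N)^{-1}\)
into itself and is a contraction there with constant \(1/4\). Its fixed point
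\(H\) is continuous in \(E\) and satisfies \(H+H^*+H^*H=-E\). So \(U:=\Id+H\)
satisfies \(U^*U=\Id-E\) and leaves every \(V_j\) invariant. Moreover,
\[
H\Pi_j=-\mathcal T\bigl(\Pi_jE\Pi_j+(H\Pi_j)^*H\Pi_j\bigr).
\]
Hence \(\norm{H\Pi_j}\le N\norm{\Pi_jE\Pi_j}+\norm{H\Pi_j}/8\), which gives the
stated bound.
\end{proof}

\end{document}
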